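# Hardy's theorem in degree three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $L$-function of every unitary cuspidal automorphic representation of $GL_3(\mathbb A_{\mathbb Q})$ has infinitely many zeros on the critical line. We also prove $\int_0^T Z(t)^3\,dt\ll T^{31/32+\varepsilon}$ for Hardy's function, which answers a question of Ivić.

## 1. Introduction

### Previous results

Hardy proved in 1914 that $\zeta(s)$ has infinitely many zeros on the critical line. Wilton obtained the analogue for Ramanujan's cusp form in 1929. Selberg and Hafner later obtained positive proportions in degrees one and two, respectively.

To my knowledge, no primitive $L$-function of degree three was known to have infinitely many critical zeros. Conrey, Kwan, Lin and Turnage-Butterbaugh [CKLT] obtain a positive proportion on average over Dirichlet twists of a self-dual $PGL_3$ form, but this says nothing about a given $L$-function. See [HMV] for a recent account of the difficulty in degree three.

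Hardy's method leads to the sum $\sum_{n\asymp N}\lambda_\pi(n)e(\alpha n^{2/3})$, and needs a bound $N^{\theta}$ with $\theta<5/6$. See [KL, §3], which credits Rajkumar's thesis for this reduction. The best known exponent for cusp forms is $17/18+\varepsilon$, due to Kaneko and Leung [KL]. It bounds the integral of the Hardy function of $\pi$ by $T^{7/6+\varepsilon}$, as does the second moment estimate of Dasgupta, Leung and Young [DLY]. Hardy's method needs $o(T)$.

For $d_3(n)$ the known exponent is $5/6+\varepsilon$. Ivić asked in 2003 whether $\int_0^TZ(t)^3dt\ll T^c$ for some $c<1$ [Iv, Problem 2]. The best known bound is $T(\log T)^{9/4}$, which comes from the third moment of $|\zeta|$ [BCR].

### New results

Let $\pi$ be a unitary cuspidal automorphic representation of $GL_3(\mathbb A_{\mathbb Q})$, with $L(s,\pi)=\sum\lambda_\pi(n)n^{-s}$. Its conductor $q$, central character and archimedean type are arbitrary.

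**Theorem 1.** *Let $\varepsilon>0$, $T\ge T_0(\pi,\varepsilon)$ and $T^{31/32+\varepsilon}\le H\le T$. Then $L(\frac12+it,\pi)$ has at least $H^2T^{-31/16-\varepsilon}$ distinct zeros of odd order with $T<t<T+H$.*

In particular there are at least $T^{1/16-\varepsilon}$ critical zeros with $T<t<2T$. By Gelbart–Jacquet, the theorem applies to the symmetric square of every non-dihedral newform.

**Theorem 2.** *Hardy's function for $\zeta(s)$ satisfies $\int_0^TZ(t)^3\,dt\ll_\varepsilon T^{31/32+\varepsilon}$.*

For $\Delta,J\ge1$, a *$(\Delta,J)$-weight* is a smooth function $V$, supported in a fixed compact subset of $(0,\infty)$, such that $V^{(j)}\ll_j\Delta^j$ for $j\ge0$ and $\operatorname{meas}(\operatorname{supp}V)\ll J/\Delta$. Both theorems follow from the next one, since $13/16<5/6$.

**Theorem 3.** *Fix a rational $\kappa>0$, and let $\lambda$ be $\lambda_\pi$ or $d_3$. If $V$ is a $(\Delta,J)$-weight with $\Delta\le N^{1/8}$, then*
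$$S:=\sum_n\lambda(n)\,e\big(\tfrac32\kappa^{1/3}n^{2/3}\big)V(n/N)\ll J^{1/2}N^{13/16+\varepsilon}.$$

### Method

We follow the scheme of Acharya, Sharma and Singh [ASS], which builds on Munshi's conductor lowering [Mu]. One localizes with a free parameter $K$, dualizes, and removes the automorphic coefficients by Cauchy–Schwarz. One then chooses $K$ to balance the diagonal against the off-diagonal.

We carry out this scheme on the group. The localization is built into a test vector, a Poincaré series replaces the delta symbol and Voronoi summation, and unfolding replaces Poisson summation. This viewpoint draws on Bernstein–Reznikov [BR], Venkatesh [Ve], Schumacher [Sc] and Nelson [Ne].

Two further observations take us below $5/6$.

1. Because $\kappa$ is rational, $S$ is a period over a *closed* orbit of the centralizer $U$ of a regular unipotent element.
2. The invariants of $U\backslash SL_3/U$ satisfy $ss'=c^3+\tilde c^3+c\tilde c\,n$. The divisor bound therefore counts the off-diagonal terms with essentially no loss.

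The diagonal and off-diagonal contributions to $|S/N|^2$ are $K^5/N$ and $K^{-3}$, which balance at $K\asymp N^{1/8}$.

### Notation

We write $A\lesssim A'$ for $A\ll_\varepsilon N^\varepsilon A'$. Constants may depend on $\pi$, $\kappa$ and the constants in the definition of a weight. We take $N$ large and put
$$N=\kappa Y^{24},\qquad B=Y^2,\quad K=Y^3,\quad P=Y^5,\quad R=Y^8 .$$
Thus $P=BK$, $R=PK$, $B^3=K^2$, $P^3=K^5$ and $\Delta\ll K$.

Let $G=SL_3(\mathbb R)$, let $E_{ij}$ be the matrix units, and embed $GL_2$ in the upper left corner of $GL_3$. Put
$$\mathsf n(y,z)=1+yE_{23}+zE_{13},\qquad \mathsf m(x)=1+xE_{12},\qquad a=\operatorname{diag}(P^{-1},1,P),$$
$$X=E_{12}+E_{23},\qquad u(x,z)=1+xX+zX^2,\qquad \psi(u(x,z))=e\big(\kappa(z-x^2/2)\big).$$
The $u(x,z)$ form an abelian group $U$ with Haar measure $dx\,dz$, and $\psi$ is a character of $U$.

We use the following scaled basis of $\mathfrak{sl}_3$:
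$$X_1=X,\quad X_2=X^2,\quad X_3=\Delta^{-1}(E_{11}-E_{33}),$$
$$(X_4,\dots,X_8)=K^{-1}(E_{12},\,E_{11}-E_{22},\,E_{21},\,E_{32},\,E_{31}).$$
For $I\subset\{1,\dots,8\}$, let $X_I$ be the product of the $X_i$ with $i\in I$, in decreasing order. It acts on functions by right differentiation.

## 2. Standard facts

We treat two cases together.

*Cuspidal case.* After absorbing a factor $(n/N)^{i\tau}$ into $V$, we may assume that the central character is trivial on $\mathbb R_{>0}$. Let $\mathcal V$ be the space of smooth vectors of $\pi_\infty$. For $v\in\mathcal V$, let $\phi_v$ be the cusp form on $GL_3(\mathbb R)$ attached to $v$ and the finite newvector. It is left invariant under the group $\Gamma_1$ of matrices in $SL_3(\mathbb Z)$ with last row $\equiv(0,0,1)\pmod q$. Put $\|v\|=\|\phi_v\|_{L^2(\Gamma_1\backslash G)}$, $\lambda=\lambda_\pi$ and $c_*=1$.

*Eisenstein case.* Let $\nu\in\mathbb R^3$ with $\sum\nu_j=0$ and $|\nu|\le1$. Let $\mathcal V$ be the smooth principal series induced from the characters $|\cdot|^{i\nu_j}$, with its usual norm. Let $\phi_v$ be the corresponding Eisenstein series for $\Gamma_1=SL_3(\mathbb Z)$. Put
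$$\sum\lambda(n)n^{-s}=\prod_j\zeta(s+i\nu_j),\qquad c_*=c_*(\nu)=\prod_{j<k}\zeta(1+i\nu_j-i\nu_k)^{-1}.$$
All estimates are uniform in $\nu$.

Write $\phi^{j,k}(g)=\int_{[0,1]^2}\phi(\mathsf n(y,z)g)\,e(-jz-ky)\,dy\,dz$.

**(F1) Fourier expansion.** There are functionals $\mathcal L_0,\mathcal L_1$ on $\mathcal V$ with $\mathcal L_j(\mathsf n(y,z)\mathsf m(x)v)=e(jx+y)\mathcal L_j(v)$ such that, writing $W_v(g)=\mathcal L_1(gv)$,
$$\phi_v^{0,1}(g)=\mathcal L_0(gv)+c_*\sum_{n\ne0}\frac{\lambda(|n|)}{|n|}W_v(\operatorname{diag}(n,1,1)g).$$
In the cuspidal case $\mathcal L_0=0$, and the formula is newvector theory [JPSS, Ma]. In the Eisenstein case $\mathcal L_1$ is the Jacquet integral, and the coefficients are given by the Casselman–Shalika formula. In both cases $\sum_{n\le x}|\lambda(n)|\ll x^{1+\varepsilon}$.

**(F2) Kirillov model.** Let $N_2=\{\mathsf m(x)\}$. Then $\|v\|^2$ is a fixed positive multiple of $\int_{N_2\backslash GL_2(\mathbb R)}|W_v|^2$; see [JS] for cusp forms and [FLO, Appendix A] for the Jacquet integral. Moreover, every smooth $W$ on $GL_2(\mathbb R)$ that satisfies $W(\mathsf m(x)h)=e(x)W(h)$ and has compact support modulo $N_2$ is the restriction of a unique $W_v$ [J, Proposition 5].

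**(F3) Bessel's inequality.** In the Eisenstein case, every bounded compactly supported $\Theta$ on $\Gamma_1\backslash G$ satisfies
$$\int_{|\nu|\le1}\ \sup_{\|v\|=1}\Big|\int_{\Gamma_1\backslash G}\phi_v\Theta\Big|^2d\nu\ll\|\Theta\|_2^2 .$$
This is part of Langlands' spectral decomposition [MW]. It extends from vectors finite under $O(3)$ to smooth vectors by continuity [La].

**(F4) Stationary phase.** Fix a smooth $\varphi$ on $(0,\infty)$ with $\varphi''>0$ and $\varphi'(1)=0$. Let $w$ be supported in a fixed compact set, with $w^{(j)}\ll A^j$ for some $A\ge1$. Then for $\Lambda\ge1$,
$$\int w(y)e(\Lambda\varphi(y))\,dy=\frac{e(\Lambda\varphi(1)+1/8)}{\sqrt{\Lambda\varphi''(1)}}\big(w(1)+O(A^3/\Lambda)\big).$$
To see this, make the phase quadratic by a change of variable and apply Parseval's formula, using $\|\widehat{w''}\|_1\ll\|w''\|_2+\|w'''\|_2$.

## 3. The sum as a period

Fix a positive integer $Q$ with $\kappa Q\in2\mathbb Z$, and let $\mathsf d=\operatorname{diag}(1,1,\kappa^{-1})$. Put
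$$\Phi_v(g)=\frac1Q\sum_{j=0}^{Q-1}\phi_v\big(\mathsf n(j/Q,0)\,\mathsf d g\mathsf d^{-1}\big).\tag{1}$$
This is left invariant under a principal congruence subgroup $\Gamma=\Gamma(M)$, where $M$ is a fixed multiple of $2Q$. Formula (1) defines a bounded operator $L^2(\Gamma_1\backslash G)\to L^2(\Gamma\backslash G)$. Its transpose preserves the class of bounded compactly supported functions.

The character $\psi$ is trivial on $\Gamma_U=\Gamma\cap U$. For a smooth function $\Phi$ on $\Gamma\backslash G$, define
$$\mathcal P(\Phi)=M^{-2}\int_{\Gamma_U\backslash U}\Phi(ua)\overline{\psi(u)}\,du .$$

### The test vector

On the open dense cell of $N_2\backslash GL_2(\mathbb R)$ use the coordinates
$$\mathbf b=\begin{pmatrix}\alpha&0\\ \beta&\delta\end{pmatrix},\qquad \xi=\delta/K,\qquad \eta=\alpha/\delta+\kappa\delta .$$
Put $V_1(\xi)=\xi^3V(\xi^3)$. Fix a smooth $\chi$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. By (F2) there is $v_0\in\mathcal V$ with
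$$W_{v_0}(\mathbf b)=V_1(\xi)\chi(\beta)\chi(\eta).$$
Indeed, on the support we have $\delta\asymp K$ and $-\alpha=K^2\xi(\kappa\xi-\eta/K)\asymp K^2$, so the support is compact in the cell.

**Lemma 4.** *We have*
$$c_*S=Q\sqrt{3\kappa}\,e(-1/8)\,N\,\mathcal P(\Phi_{v_0})+O(N^{17/24+\varepsilon}).$$

*Proof.* We first show that $\mathcal L_0(hv_0)=0$ for $h\in GL_2(\mathbb R)$. Let
$$\mathcal C=E_{23}^2E_{12}+E_{13}E_{23}(E_{11}-E_{22})-E_{13}^2E_{21}.$$
For $k=1,2$ we have $\mathcal L_j(hE_{k3}v)=2\pi i\,h_{2k}\mathcal L_j(hv)$. Also
$$h_{22}^2E_{12}+h_{21}h_{22}(E_{11}-E_{22})-h_{21}^2E_{21}=(\det h)\,h^{-1}E_{12}h .$$
Hence $\mathcal L_j(h\,\mathcal Cv)=(2\pi i)^3j\det(h)\,\mathcal L_j(hv)$. The case $j=1$ and (F2) show that $v_0\in\mathcal C\mathcal V$. The case $j=0$ then gives the claim.

Write $\phi=\phi_{v_0}$ and $\mathsf w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Left invariance under $SL_2(\mathbb Z)$ gives $\phi^{1,k}(g)=\phi^{0,1}(\mathsf w\,\mathsf m(k)g)$, a relation familiar from the proof of the Voronoi formula [MS].

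We have $\mathsf d\,u(x,z)\mathsf d^{-1}=\mathsf n(\kappa x,\kappa z)\mathsf m(x)$. So the mean over $z$ of $\Phi_{v_0}(u(x,z)a)\overline{\psi(u(x,z))}$ is
$$\sum_{k\in Q\mathbb Z}e\Big(\frac{\kappa x^2}2+\kappa kx\Big)\phi^{1,k}(\mathsf m(x)a)=\sum_{k\in Q\mathbb Z}e\Big(\frac{\kappa(x+k)^2}2\Big)\phi^{0,1}(\mathsf w\,\mathsf m(x+k)a).$$
Taking the mean over $x$ gives
$$Q\,\mathcal P(\Phi_{v_0})=\int_{\mathbb R}e(\kappa x^2/2)\,\phi^{0,1}(\mathsf w\,\mathsf m(x)a)\,dx .$$

Modulo positive scalars, $a=\operatorname{diag}(P^{-2},P^{-1},1)$. Moreover
$$\operatorname{diag}(-n,1)\,\mathsf w\,\mathsf m(x)=\mathsf m(n/x)\begin{pmatrix}-n/x&0\\1&x\end{pmatrix}.$$
Thus (F1) yields
$$Q\,\mathcal P(\Phi_{v_0})=c_*\sum_{n\ne0}\frac{\lambda(|n|)}{|n|}\int V_1\Big(\frac xR\Big)\chi\Big(\frac{\kappa x-n/x^2}{P}\Big)e\Big(\frac nx+\frac{\kappa x^2}2\Big)dx .$$
Only positive $n\asymp N$ contribute. Substitute $x=(n/\kappa)^{1/3}y$, and apply (F4) with $\varphi(y)=1/y+y^2/2$, $\Lambda=\kappa^{1/3}n^{2/3}$ and $A=K$. The integral equals
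$$\frac{e(1/8)}{\sqrt{3\kappa}}\,e\big(\tfrac32\kappa^{1/3}n^{2/3}\big)\frac nNV\Big(\frac nN\Big)+O(K^3R^{-2}).$$
Since $K^3R^{-2}=Y^{-7}$, the lemma follows. ∎

**Lemma 5.** *For each $I$ we have $X_I\Phi_{v_0}=\Phi_{v_I}$ with $\|v_I\|^2\ll J/(\Delta K^3)$.*

*Proof.* Call $F(\xi,\beta,\eta)$ *admissible* if it is supported in $\operatorname{supp}V_1\times[-2,2]^2$ and satisfies $\partial_\xi^i\partial_\beta^j\partial_\eta^kF\ll_{i,j,k}\Delta^i$. The function $W_{v_0}(\mathbf b)$ is admissible. On this support the invariant measure is
$$\frac{d\alpha\,d\beta\,d\delta}{\alpha^2|\delta|}\asymp K^{-3}\,d\xi\,d\beta\,d\eta .$$
So $\|v\|^2\ll J/(\Delta K^3)$ whenever $W_v(\mathbf b)$ is admissible.

Say that an operator *costs* $A$ if $A^{-1}$ times it preserves admissibility. We have $X_i\Phi_v=\Phi_{(\mathsf dX_i\mathsf d^{-1})v}$. It therefore suffices to show that $E_{12}+\kappa E_{23}$ and $E_{13}$ cost $1$, that $E_{11}-E_{33}$ costs $\Delta$, and that every $E_{ij}$ costs $K$.

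Multiplication by $\alpha^{\pm1}$ costs $K^{\pm2}$, and multiplication by $\delta^{\pm1}$ costs $K^{\pm1}$. The operators
$$\alpha\partial_\alpha=(\eta-\kappa K\xi)\partial_\eta,\qquad \delta\partial_\delta=\xi\partial_\xi+(2\kappa K\xi-\eta)\partial_\eta$$
cost $K$. Put $\iota=2\pi i$. Matrix multiplication gives the following actions on $W_v(\mathbf b)$:
$$E_{11}=\alpha\partial_\alpha+\beta\partial_\beta,\quad E_{22}=\delta\partial_\delta,\quad E_{21}=\delta\partial_\beta,\quad E_{13}=\iota\beta,\quad E_{23}=\iota\delta,$$
$$E_{12}=\iota\frac\alpha\delta+\frac\beta\delta(\delta\partial_\delta-\alpha\partial_\alpha),\qquad E_{33}=-E_{11}-E_{22}.$$
All of these cost $K$, and $E_{13}$ costs $1$. Furthermore
$$E_{12}+\kappa E_{23}=\iota\eta+\frac\beta\delta(\delta\partial_\delta-\alpha\partial_\alpha),\qquad E_{11}-E_{33}=\xi\partial_\xi+2\beta\partial_\beta+\eta\partial_\eta$$
cost $1$ and $\Delta$ respectively.

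It remains to treat $E_{31}$ and $E_{32}$. By Capelli's theorem, the row determinant of $(E_{ij}+(t+i-1)\delta_{ij})$ is central in the enveloping algebra. It therefore acts on $\mathcal V$ by a scalar polynomial $\omega(t)$, whose coefficients are bounded.

Put $A_i=E_{ii}+t+i-1$. Since $\mathcal L_1E_{12}=\mathcal L_1E_{23}=\iota\mathcal L_1$ and $\mathcal L_1E_{13}=0$, expanding the determinant gives
$$\mathcal L_1\big(A_1A_2A_3-\iota E_{32}A_1-\iota E_{21}A_3+\iota^2E_{31}\big)=\omega(t)\mathcal L_1 .$$
Give $E_{11},E_{22}$ weight $1$ and $E_{21}$ weight $2$. Comparing the coefficients of $t$, and then setting $t=0$, we obtain
$$\mathcal L_1E_{32}=\mathcal L_1\mathcal D_2,\qquad \mathcal L_1E_{31}=\mathcal L_1\mathcal D_3 .$$
Here $\mathcal D_j$ is a polynomial in $E_{11},E_{22},E_{21}$ of weight at most $j$, with bounded coefficients.

The function $\mathcal L_1(\mathcal D_j\mathbf bv)$ arises from $W_v(\mathbf b)$ by left differentiation. On the left, $E_{11},E_{22},E_{21}$ act as $\alpha\partial_\alpha$, $\beta\partial_\beta+\delta\partial_\delta$ and $\alpha\partial_\beta$. These cost $K$, $K$ and $K^2$, so passing to $\mathcal L_1(\mathcal D_j\mathbf bv)$ costs $K^j$. Finally,
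$$\mathbf bE_{31}\mathbf b^{-1}=\frac1\alpha E_{31},\qquad \mathbf bE_{32}\mathbf b^{-1}=\frac1\delta E_{32}-\frac\beta{\alpha\delta}E_{31}.$$
Hence $E_{31}$ and $E_{32}$ cost $K$. ∎

## 4. Proof of Theorem 3

The main estimate involves no automorphic forms. It is proved in §5.

**Proposition 6.** *There are bounded compactly supported functions $\Theta_I$ on $\Gamma\backslash G$ with $\|\Theta_I\|_2^2\lesssim\Delta$ such that, for every smooth $\Phi$ on $\Gamma\backslash G$,*
$$\mathcal P(\Phi)=\sum_I\int_{\Gamma\backslash G}(X_I\Phi)\,\Theta_I .$$

In the cuspidal case, Lemmas 4 and 5, Proposition 6 and Cauchy–Schwarz give
$$S\lesssim N\Big(\frac{J}{\Delta K^3}\Big)^{1/2}\Delta^{1/2}+N^{17/24}\ll J^{1/2}N^{13/16}.$$

In the Eisenstein case, put $\mathcal G(\nu)=c_*(\nu)S(\nu)$. Move the $\Theta_I$ to $\Gamma_1\backslash G$ by the transpose of (1). They do not depend on $\nu$, so the same argument with (F3) gives
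$$\|\mathcal G\|_{L^2(|\nu|\le1)}\lesssim J^{1/2}N^{13/16}.$$
Trivially, each fixed derivative of $\mathcal G$ is $O(N^2)$. Sobolev embedding and interpolation on the disc give
$$\|\mathcal G\|_{C^3}\ll\|\mathcal G\|_{H^5}\ll_m\|\mathcal G\|_{2}^{1-5/m}\|\mathcal G\|_{H^m}^{5/m}.$$
Taking $m$ large, we get $\|\mathcal G\|_{C^3}\lesssim J^{1/2}N^{13/16}$.

Along a fixed generic line through $0$, the function $c_*$ vanishes to order exactly three. So $S(0)$ is a constant multiple of a third derivative of $\mathcal G$ at $0$. Since $\lambda=d_3$ at $\nu=0$, Theorem 3 follows. ∎

## 5. Proof of Proposition 6

### 5.1. Unfolding

Fix a small $\rho>0$. Integration by parts gives
$$\Phi(g)=\int_0^\rho\big(\rho^{-1}\Phi-(1-t/\rho)X_i\Phi\big)(g\exp tX_i)\,dt .$$
Apply this for $i=1,\dots,8$ in turn. We obtain
$$\Phi(g)=\sum_I\int_Gf_I(y)\,(X_I\Phi)(gy)\,dy,$$
with real functions $f_I$ supported in
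$$\Omega=\{\exp(t_1X_1)\cdots\exp(t_8X_8):0\le t_i\le\rho\}.$$
Haar measure on $\Omega$ is $\asymp(\Delta K^5)^{-1}dt$. Hence $\|f_I\|_\infty\ll\Delta K^5$ and $\|f_I\|_1\ll1$.

The identity in Proposition 6 now holds with
$$\Theta_I(g)=M^{-2}\int_{\Gamma_U\backslash U}\sum_{\gamma\in\Gamma}f_I(a^{-1}u^{-1}\gamma g)\overline{\psi(u)}\,du .$$
Put $F(y)=(\Delta K^5)^{-1}\int_Gf_I(yg)f_I(g)\,dg$. Then $F\ll1$, and $F$ is supported in $\Omega\Omega^{-1}$. Unfolding and using $K^5=P^3$, we find $\|\Theta_I\|_2^2=M^{-4}\Delta\,\mathcal T$, where
$$\mathcal T=P^3\iint_{(\Gamma_U\backslash U)^2}\sum_{\gamma\in\Gamma}F(a^{-1}u_2^{-1}\gamma u_1a)\,\psi(u_1)\overline{\psi(u_2)}\,du_1\,du_2 .$$
We must show that $\mathcal T\lesssim1$.

Write $\tilde h=h^{-1}$. Every element of $\Omega\Omega^{-1}$ has the form $\operatorname{diag}(t,1,t^{-1})u(x,z)+O(1/K)$, with $t\asymp1$ and $x,z\ll1$. Conjugation by $a$ multiplies the $(i,j)$ entry by $P^{i-j}$. So $a\Omega\Omega^{-1}a^{-1}$ lies in the set $\mathcal R$ of $h\in G$ such that both $h$ and its inverse satisfy
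$$\begin{gathered}h_{31}\ll P^2/K,\qquad h_{21},h_{32}\ll B,\qquad h_{22}-1\ll 1/K,\qquad 0<h_{11},h_{33}\asymp1,\\ h_{12},h_{23}\ll 1/P,\qquad h_{13}\ll1/P^2,\qquad h_{23}+\tilde h_{12}\ll1/(PK),\end{gathered}\tag{2}$$
with suitable fixed constants. Define
$$\mu(\gamma)=P^3\operatorname{meas}\{(u_1,u_2)\in U^2:u_2^{-1}\gamma u_1\in\mathcal R\}.$$
The double coset $\Gamma_U\gamma\Gamma_U$ contributes $O(\mu(\gamma))$ to $\mathcal T$. Note that $\mu(\gamma^{-1})=\mu(\gamma)$.

Let $U_{\mathbb Z}=U\cap SL_3(\mathbb Z)$. A *class* is a double coset in $U_{\mathbb Z}\backslash SL_3(\mathbb Z)/U_{\mathbb Z}$. Each class contains $O(1)$ double cosets of $\Gamma_U$. We will sum $\mu$ over classes, except for two families that are treated directly.

### 5.2. Invariants

For $h\in G$ put
$$c=h_{31},\quad \tilde c=\tilde h_{31},\quad b=h_{32},\quad r=\tilde h_{21},\quad b'=h_{21},\quad r'=\tilde h_{32},$$
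$$d=c+\tilde c,\quad C=\max(|c|,|\tilde c|),\quad \sigma=b-r,\quad\sigma'=b'-r',$$
$$s=\tilde cb+cr=db-c\sigma,\qquad s'=\tilde cb'+cr'=db'-c\sigma',$$
$$n=\operatorname{tr}(XhX\tilde h)=b'r+br'+h_{22}\tilde c+\tilde h_{22}c,\qquad k=n-3d .$$
Replacing $h$ by $u(x_2,z_2)^{-1}h\,u(x_1,z_1)$ fixes $c$, $\tilde c$ and $n$, and sends
$$(b,r,b',r')\mapsto(b+cx_1,\ r-\tilde cx_1,\ b'-cx_2,\ r'+\tilde cx_2).\tag{3}$$
So $c,\tilde c,d,s,s',k$ depend only on $UhU$. Inversion exchanges $c$ with $\tilde c$ and $s$ with $s'$, and fixes $k$.

The cofactor formulas give
$$bb'=\tilde c+h_{22}c,\qquad rr'=c+\tilde h_{22}\tilde c .\tag{4}$$
Multiplying out $ss'$ and using (4), we get the key identity
$$ss'=c^3+\tilde c^3+c\tilde c\,n=d^3+c\tilde c\,k .\tag{5}$$
Now insert $s=db-c\sigma$ and $s'=db'-c\sigma'$ into (5), use (4), and cancel $c$. This gives
$$\tilde ck=(h_{22}-1)d^2-d(b\sigma'+b'\sigma)+c\sigma\sigma',$$
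which also holds for $c=0$ by continuity.

Let $h\in\mathcal R$ with $C>0$. By inversion we may assume $|\tilde c|=C$. The last identity then gives
$$k\ll|d|/K+B(|\sigma|+|\sigma'|).\tag{6}$$
From (2), (4) and (6) we also have
$$C\ll B^2K,\qquad d,k\ll B^2,\qquad s,s'\ll CB.\tag{7}$$
All sums below are restricted to these ranges.

**Lemma 7.** *Let $\gamma\in SL_3(\mathbb Z)$ with $C>0$.*

*(a) We have $\displaystyle\mu(\gamma)\lesssim\frac{B}{C\,(C+K|d|+K^2|k|)}$.*

*(b) If $d=0$ and $(s,s')\neq(0,0)$, then $\mu(\gamma)\lesssim K^{-2}(|s|+|s'|)^{-1}$.*

*(c) If $d=s=s'=0$, then $\mu(\gamma)\ll C^{-3/2}K^{-1/2}$.*

*Proof.* Let $h=u(x_2,z_2)^{-1}\gamma\,u(x_1,z_1)$, and first fix $x_1,x_2$. The four quantities
$$h_{33},\qquad \tilde h_{11},\qquad h_{23},\qquad h_{23}+\tilde h_{12}$$
do not depend on $z_2$. They are affine in $z_1$, with slopes $c,\ -\tilde c,\ b',\ \sigma'$. For fixed $z_1$, the entry $h_{13}$ is affine in $z_2$ with slope $-h_{33}$.

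Apply (2) to these quantities, and then argue in the same way with $\tilde h$. The set of $(z_1,z_2)$ with $h\in\mathcal R$ has area
$$\ll\frac{P^{-2}}{C+P(|b|+|b'|)+PK(|\sigma|+|\sigma'|)}.\tag{8}$$
This bound is valid for $C=0$ too.

Suppose that this set is nonempty. Then (4) gives $K|d|\ll P|b'|+C$. Together with (6), this shows that the denominator in (8) is $\gg C+K|d|+K^2|k|$.

We may assume $|\tilde c|=C$. By (3), the map $(x_1,x_2)\mapsto(r,r')$ has Jacobian of absolute value $C^2$. By (2) and (4), we have $r,r'\ll B$ and $rr'=d+O(C/K)$. These conditions define a region of area $\lesssim C/K$. So $(x_1,x_2)$ lies in a set of area $\lesssim1/(CK)$, and (a) follows.

If $d=0$, then $|\sigma|+|\sigma'|=(|s|+|s'|)/C$. Using this in (8) gives (b).

In case (c) we have $b=r$ and $b'=r'$. Hence
$$\mu(\gamma)\ll C^{-2}\iint_{rr'\ll C/K}\frac{dr\,dr'}{|r|+|r'|}\ll C^{-2}(C/K)^{1/2}.\qquad∎$$

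### 5.3. Classes with given invariants

Suppose $c\tilde c\ne0$, and let $\ell=\gcd(c,\tilde c)$. A subscript $0$ denotes division by $\ell$, as in $c_0,\tilde c_0,d_0,C_0,s_0,s_0'$. Then (5) becomes
$$s_0s_0'=\ell d_0^3+c_0\tilde c_0k .\tag{9}$$

**Lemma 8.** *The number $\mathfrak m$ of classes with given $(c,\tilde c,s,s')$, where $c\tilde c\neq0$, satisfies*
$$\mathfrak m\le\tau(\ell)\,\min\{(\ell,s_0),(\ell,s_0')\}\,\gcd(\ell,s_0^2,s_0'^2).$$
*In particular, $\mathfrak m\le\tau(\ell)(\ell,c_0\tilde c_0k)^2$.*

*Proof.* The $(3,1)$ entry of $\gamma\tilde\gamma=1$ reads
$$c\,\tilde\gamma_{11}+br+\tilde c\,\gamma_{33}=0.\tag{10}$$
So $\ell\mid br$.

*Step 1: the pair $(b,r)$.* The integer solutions of $\tilde c_0b+c_0r=s_0$ form a progression with step $(c_0,-\tilde c_0)$. Right multiplication by $U_{\mathbb Z}$ shifts by multiples of $\ell$ steps. We count the positions modulo $\ell$ at which $\ell\mid br$.

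Let $p^i\,\|\,\ell$ and $p^j=(p^i,s_0)$. By symmetry assume $p\nmid c_0$. We must count $b$ modulo $p^i$ with
$$b(s_0-\tilde c_0b)\equiv0\pmod{p^i}.$$
There are at most $2p^j$ solutions. This is trivial if $j=i$, so let $j<i$. If $p^{j+1}\mid\tilde c_0b$, then $p^{i-j}\mid b$. Otherwise, dividing by $\tilde c_0b$ shows that $b\in s_0/\tilde c_0+p^{i-j}\mathbb Z_p$.

Hence there are at most $\tau(\ell)(\ell,s_0)$ inequivalent pairs $(b,r)$.

*Step 2: the remaining freedom.* Let $\gamma,\gamma^*\in G$ share the values $c,\tilde c,b,r,s'$. Choose $z\in\mathbb R$ such that $\gamma u(0,z)$ and $\gamma^*$ have the same last row. By (10), their inverses have the same first column. Hence $\gamma^*=u\,\gamma\,u(0,z)$ with $u$ upper unitriangular.

Left multiplication by $u$ changes $s'$ by $c\tilde c(u_{23}-u_{12})$. So $u\in U$. Put $x=u_{12}$.

Now suppose that $\gamma$ and $\gamma^*$ are integral. Comparing the entries of the two matrices and of their inverses shows that the following are integers:
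$$zc,\quad z\tilde c,\quad xc,\quad x\tilde c,\quad xb,\quad xr,\quad zb'+x\gamma^*_{33},\quad zr'+x\tilde\gamma^*_{11}.$$
Let $g$ be the largest modulus for which $\gamma$ is upper triangular. Then
$$g=\gcd(\ell,b,r)=\gcd(\ell,b',r'),$$
so $g$ divides both $s_0$ and $s_0'$. The list shows that $\ell z$ and $gx$ are integers, and then that $g^2z$ is an integer.

Thus $z$ takes at most $(\ell,g^2)$ values modulo $1$. Two matrices $\gamma^*$ with the same $z$ modulo $1$ lie in the same class.

This proves the bound with the factor $(\ell,s_0)$, and inversion gives it with $(\ell,s_0')$. Each gcd in the bound divides $(\ell,s_0s_0')$, which equals $(\ell,c_0\tilde c_0k)$ by (9). ∎

### 5.4. The terms with $c\tilde c\ne0$

We use repeatedly the bound $\sum_{1\le j\le x}(j,m)\le x\tau(|m|)$ for $m\neq0$. By (5), the triple $(c,\tilde c,k)$ leaves $\lesssim1$ choices for $(s,s')$, unless exactly one of $s,s'$ vanishes. In that case we may assume by inversion that $s'=0$.

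**Case 1: $dk\ne0$, and $s,s'$ are both zero or both nonzero.** Here $\mathfrak m\lesssim\ell\,(\ell,c_0\tilde c_0k)$. By Lemma 7(a), the total is
$$\lesssim\frac B{K^2}\sum_{c_0,d_0,k}\frac1{C_0|k|}\sum_{\ell\ll B^2/|d_0|}(\ell,c_0\tilde c_0k)\lesssim\frac{B^3}{K^2}\sum_{c_0,d_0,k}\frac1{|c_0d_0k|}\lesssim1 .$$

**Case 2: $dk\ne0$ and $s'=0\ne s$.** Summing $\mathfrak m\lesssim\ell\,(\ell,s_0)$ over $0<|s_0|\ll C_0B$ gives $\lesssim CB$. So each pair $(c,\tilde c)$ contributes $\lesssim B^2/(K^2|k|)$.

By (9), $\ell d_0^3=-c_0\tilde c_0k$. Since $(d_0,c_0\tilde c_0)=1$, we have $\ell=j|c_0\tilde c_0|$ and $|k|=j|d_0|^3$ for some integer $j\ge1$. Also $|c_0\tilde c_0|\le|d|\ll B^2$, so each $d_0$ allows $O(B)$ values of $c_0$. The total is
$$\lesssim\frac{B^3}{K^2}\sum_{j,d_0}\frac1{j|d_0|^3}\lesssim1 .$$

**Case 3: $d\neq0$ and $k=0$.** Now $s_0s_0'=\ell d_0^3\neq0$. Write $|d|=d_1d_2$, with $d_1$ squarefull, $d_2$ squarefree and $(d_1,d_2)=1$.

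A prime $p$ dividing $\ell$, $s_0$ and $s_0'$ satisfies $p^2\mid\ell d_0^3$, and hence $p^2\mid d$. Also $(\ell,s_0)(\ell,s_0')$ divides $(\ell^2,\ell d_0^3)$. So Lemma 8 gives
$$\mathfrak m\lesssim(\ell,d_1)\,\ell^{1/2}(\ell,d_0^3)^{1/2}.$$
With Lemma 7(a), this yields
$$\mathfrak m\,\mu\lesssim\frac{B}{KC_0}\cdot\frac{(\ell,d_1)}{\ell|d_0|}\Big(\frac{(\ell,d_0^3)}{\ell}\Big)^{1/2}\le\frac{B}{KC_0}\cdot\frac1{d_1^{1/4}d_2}.$$
The last inequality holds prime by prime. At primes dividing $d_1$, use $\min(1,t)^{1/2}\le t^{1/4}$.

Sum over $c_0$, over $\ell\mid d$, and over $d\ll B^2$. There are $O(\sqrt x)$ squarefull numbers up to $x$, so the total is $\lesssim B^{3/2}/K=1$.

**Case 4: $d=0$ and $k\ne0$.** Here $C=\ell$, $s_0s_0'=-k$ and $\mathfrak m\lesssim(\ell,k)^2$. Sorting by the value of $(\ell,k)$, which is $O(B^2)$, the total is
$$\lesssim\frac B{K^2}\sum_{\ell,k}\frac{(\ell,k)^2}{\ell|k|}\lesssim\frac{B^3}{K^2}=1 .$$

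**Case 5: $d=k=0$ and $s'=0\neq s$.** Here $0<|s_0|\ll B$ and $\mathfrak m\lesssim|s_0|(\ell,s_0^2)$. By Lemma 7(b), the total is
$$\lesssim K^{-2}\sum_{s_0,\ell}\frac{(\ell,s_0^2)}{\ell}\lesssim \frac{B}{K^2}\le1 .$$

**Case 6: $d=s=s'=0$.** Here we need the oscillation of $\psi$, and we work with $\Gamma$ itself. Let
$$w_c=\begin{pmatrix}0&0&-1/c\\0&1&0\\c&0&0\end{pmatrix}.$$
By (3) and Step 2 of Lemma 8, we can write $\gamma=u'w_cu$ with $u=u(y,D/c)$ and $u'=u(y',A/c)$. Explicitly,
$$\gamma=\begin{pmatrix}A&y'+Ay&(AD-1)/c+yy'\\ cy'&1+cyy'&y+Dy'\\ c&cy&D\end{pmatrix}.$$
This representation is unique. So the double cosets of $\Gamma_U$ correspond to those $y,y'\in[0,M)$ and $A,D$ modulo $Mc$ for which $\gamma\in\Gamma$.

After a change of variables, each such double coset contributes $\overline{\psi(u)\psi(u')}\,\mathcal I(c)$ to $\mathcal T$. The factor $\mathcal I(c)$ depends only on $c$, and Lemma 7(c) gives $\mathcal I(c)\ll|c|^{-3/2}K^{-1/2}$.

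We now read off the integrality conditions.

- The $(1,2)$ and $(2,3)$ entries show that $y$ and $y'$ have the same denominator $j$, and that $AD\equiv1\pmod j$.
- The $(1,3)$ entry gives $AD\equiv1-cyy'\pmod{Mc}$.
- Since $j\mid c$, it follows that $j\mid cyy'$, and so $j^3\mid c$.

Every prime factor of $c$ therefore divides $c/j^2$, and hence divides $cyy'$. Since $M\mid c$, the number $\theta=1-cyy'$ is a unit modulo $Mc$.

Fix $c$, $j$, and one of the $O(j^2)$ pairs $(y,y')$. Then $A\equiv\theta\overline D\pmod{Mc}$. The remaining conditions are linear congruences for $A$ or $D$ modulo divisors of $Mj$. If they are consistent, they confine the unit $D$ to one residue class modulo a divisor of $Mc$.

Up to a constant of modulus one, the summand is
$$e\Big(-\frac{\kappa M(D+\theta\overline D)}{Mc}\Big),$$
and $\kappa M$ is a fixed nonzero integer. Detect the residue class with additive characters, and apply Weil's bound $|S(m_1,m_2;m)|\le\tau(m)(m_1,m_2,m)^{1/2}m^{1/2}$. The sum over $D$ is $\lesssim|c|^{1/2}$. The total is
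$$\lesssim K^{-1/2}\sum_c\sum_{j^3\mid c}\frac{j^2}{|c|}\lesssim K^{-1/2}.$$

### 5.5. The terms with $c\tilde c=0$

**Case 7: exactly one of $c,\tilde c$ vanishes.** By inversion assume $c=0$. Then $b,b'$ are nonzero invariants of size $O(B)$, and
$$\tilde c=d=bb',\qquad k=bb'(\gamma_{22}-3)-b'^2\gamma_{33}-b^2\gamma_{11}.$$
Let $g=(b,b')$, so that $g^2\mid k$. We claim that at most $g^3$ classes have given $(b,b',k)$.

Using $U_{\mathbb Z}$, reduce $\gamma_{33}$ modulo $b$ and $\gamma_{11}$ modulo $b'$. The value of $k$ determines them modulo $b/g$ and $b'/g$. This leaves at most $g^2$ choices, and each determines $\gamma_{22}$.

Using the integral elements $u(0,z)$, reduce $\gamma_{23}$ modulo $b'$ and $\gamma_{12}$ modulo $b$. We have $(\gamma_{11},b')=(\gamma_{33},b)=1$ and
$$\gamma_{11}(\gamma_{22}\gamma_{33}-b\gamma_{23})-b'(\gamma_{12}\gamma_{33}-b\gamma_{13})=1 .$$
This leaves at most $g$ choices for $\gamma_{23}$, and each determines $\gamma_{12}$ and $\gamma_{13}$. The claim follows.

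Apply Lemma 7(a), separating $k=0$ from $k\neq0$. The total is
$$\lesssim\sum_{b,b'}\frac{g^3B}{|bb'|}\Big(\frac1{K|bb'|}+\frac1{K^2g^2}\Big)\ll\frac BK\sum_{b,b'}\frac{(b,b')}{|bb'|}\lesssim\frac BK\le1 .$$

**Case 8: $c=\tilde c=0$ and $(b,b')\ne(0,0)$.** By (4), $bb'=0$. Reflection in the antidiagonal is an anti-automorphism that fixes $U$, preserves $\mathcal R$, and exchanges $b$ with $b'$. So we may assume $b=0$. Then (2) forces $\gamma_{33}=1$, and
$$\sigma'=b',\qquad h_{22}=\gamma_{22}+b'x_1,\qquad \tilde h_{22}=\gamma_{11}-b'x_2 .$$
By (2) and (8), $\mu(\gamma)\ll|Kb'|^{-3}$.

We can reduce $\gamma_{11},\gamma_{22},\gamma_{23}$ modulo $b'$ and arrange $\gamma_{13}=0$. The determinant then fixes $\gamma_{12}$. So each $b'$ gives at most $|b'|^3$ classes, and the total is $O(B/K^3)$.

**Case 9: $\gamma$ is upper triangular.** By (2), $\gamma$ is unipotent and $\gamma_{12}-\gamma_{23}=h_{12}-h_{23}\ll1/P$. So $\gamma\in\Gamma_U$. These terms contribute $\ll P^3\operatorname{meas}(U\cap\mathcal R)\ll1$.

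The nine cases give $\mathcal T\lesssim1$, which proves Proposition 6. ∎

## 6. Proofs of Theorems 1 and 2

Let $L(s)=\sum\lambda(n)n^{-s}$ be $L(s,\pi)$, or $\zeta(s)^3$ with $q=1$. The functional equation provides a real function $\vartheta$ such that
$$\mathcal Z(t)=e^{i\vartheta(t)}L(\tfrac12+it)$$
is real and real-analytic. For $\zeta^3$ we have $\mathcal Z=Z^3$. By Stirling's formula, for large $t$,
$$\vartheta(t)=\frac{3t}2\log\frac t{2\pi e}+\frac t2\log q+\vartheta_0(t),\qquad \vartheta_0^{(j)}(t)\ll_jt^{-j}\quad(j\ge1).$$

**Lemma 9.** *If $V$ is a $(\Delta,J)$-weight with $\Delta\le T^{1/16}$, then*
$$\int L(\tfrac12+it)V(t/T)\,dt=T\int V+O(1),\tag{11}$$
$$\int\mathcal Z(t)V(t/T)\,dt\ll J^{1/2}T^{31/32+\varepsilon}.\tag{12}$$

*Proof.* For $t\asymp T$ we have
$$L(\tfrac12+it)=\sum_n\lambda(n)n^{-1/2-it}\chi(n/T^4)+O(T^{-10}).$$
This follows from Mellin inversion, on moving the contour far to the left and using the functional equation. The pole of $\zeta^3$ contributes negligibly, since the Mellin transform of $\chi$ decays rapidly.

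Insert this into (11). Repeated integration by parts disposes of all $n\ge2$, and (11) follows.

For (12), put $N=T^{3/2}$ and $\Lambda_n=(n^2/q)^{1/3}$. Integration by parts disposes of all $n$ except $n\asymp N$. For these, substitute $t=2\pi\Lambda_ny$ and apply (F4) with $\varphi(y)=\frac32y(\log y-1)$. The integral in (12) becomes a constant multiple of
$$\sum_n\lambda(n)n^{-1/6}e\big(-\tfrac32\Lambda_n\big)e^{i\vartheta_0(2\pi\Lambda_n)}V(2\pi\Lambda_n/T)+O(\Delta^3T^{1/4+\varepsilon}).$$
Take complex conjugates and apply Theorem 3, with $\kappa=1/q$, to the contragredient of $\pi$ or to $d_3$. The sum is
$$\lesssim J^{1/2}N^{13/16-1/6}=J^{1/2}T^{31/32}.\qquad∎$$

*Proof of Theorem 1.* Let $J=\lceil H^2T^{-31/16-\varepsilon}\rceil$, and suppose that $\mathcal Z$ has fewer than $J$ zeros of odd order in $(T,T+H)$. Divide this interval into $2J$ equal parts. On at least $J$ of them, $\mathcal Z$ does not change sign.

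Place a rescaled copy of a fixed nonnegative bump function inside each of $J$ such parts, and multiply it by the sign of $\mathcal Z$ there. Call the sum $V(t/T)$. Both $V$ and $|V|$ are $(\Delta,J)$-weights, with $\Delta=2JT/H\le T^{1/16}$. By Lemma 9,
$$H\ll\Big|\int L(\tfrac12+it)\,|V(t/T)|\,dt\Big|\le\int\mathcal Z(t)V(t/T)\,dt\ll J^{1/2}T^{31/32+\varepsilon/4}\ll HT^{-\varepsilon/4}.$$
This is impossible for large $T$. ∎

*Proof of Theorem 2.* Use a smooth dyadic partition towards the endpoints of $[1,2]$. This writes $1_{[1,2]}$ as a sum of $O(\log T)$ many $(\Delta,1)$-weights with $\Delta\le T^{1/16}$, plus a bounded remainder supported within $O(T^{-1/16})$ of $\{1,2\}$.

By (12), the weights contribute $O(T^{31/32+\varepsilon})$ to $\int_T^{2T}Z^3$. Heath-Brown's asymptotic formula for $\int_0^T|\zeta(\frac12+it)|^4dt$ has error term $O(T^{7/8+\varepsilon})$ [HB]. With Hölder's inequality, it shows that the remainder contributes $O(T^{15/16+\varepsilon})$. Summing over dyadic ranges completes the proof. ∎
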